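\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ini}{\mathrm{in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Euler limits for inelastic hard spheres]{Compressible and pressureless Euler limits for the Boltzmann equation of inelastic hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hydrodynamic limit of the three-dimensional Boltzmann equation for a freely cooling gas of inelastic hard spheres. The restitution coefficient $e$ is tied to the Knudsen number $\epsilon$ by $1-e^2=\lambda\epsilon^a$, with a free exponent $a\in(0,1]$. The initial datum is an arbitrary smooth local Maxwellian, with no smallness condition. For $a=1$ the solution converges at the rate $\epsilon$ to the compressible Euler system with Haff's cooling term, and it obeys the laws of Newton and Fourier at the next order. For $0<a<1$ it converges at the rate $\epsilon^{1-a}$ to the pressureless Euler system. In that case the temperature falls by a factor of order $\epsilon^{2-2a}$ according to an explicit local Haff law, and the gas stays in local equilibrium on the scale of its own thermal speed. Both limits hold on every compact subinterval of the lifespan of the smooth flow. The proof combines the scaling and macro-micro energy method of \cite{DYY} with a velocity weight that is Gaussian in the bulk and exponential in the tail.
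\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Boltzmann equation for inelastic hard spheres is the basic kinetic model of rapid granular flows; see the surveys of Villani \cite{Vi} and Carrillo-Hu-Ma-Rey \cite{CHMR}. Its spatially homogeneous theory is well developed. Bobylev-Gamba-Panferov \cite{BGP} determined the high-energy tails, and Mischler-Mouhot \cite{MM1,MM2} proved Haff's cooling law and the stability of the self-similar profile for small inelasticity. With spatial dependence, solutions were constructed near vacuum by Alonso \cite{Al} and near a heated steady state by Tristani \cite{Tr}. In applications, however, granular gases are mostly described by compressible fluid equations with an energy sink \cite{Haff,BDKS,SG}. This paper is about the derivation of those equations.

\subsection{Problem}
Let $\T^3=(\R/2\pi\mathbb Z)^3$. The distribution function $F(t,x,v)\ge0$ solves
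\begin{equation}\label{1.1}
\partial_tF+v\cdot\nabla_xF=\frac1\epsilon Q_e(F,F),\qquad x\in\T^3,\ v\in\R^3,
\end{equation}
where $\epsilon>0$ is the Knudsen number and $e\in[0,1]$ is the restitution coefficient. The operator $Q_e=Q_e^+-Q^-$ is defined by
\begin{equation}\label{1.2}
\int Q_e(f,g)\varphi\,dv=\iiint f(v_*)g(v)|V|\{\varphi(v')-\varphi(v)\}\,d\omega\,dv_*dv .
\end{equation}
Here $d\omega$ is the uniform probability on $\mathbb S^2$ and
\[
V=v-v_*,\qquad v'=v-\frac{1+e}{4}(V-|V|\omega),\qquad v_*'=v+v_*-v'.
\]
The loss term is $Q^-(f,g)=\nu_fg$ with $\nu_f=|\cdot|*f$, and it does not depend on $e$. Collisions conserve mass and momentum, but
\begin{equation}\label{1.3}
|v'|^2+|v_*'|^2-|v|^2-|v_*|^2=-\frac{1-e^2}{4}|V|(|V|-V\cdot\omega)\le0 .
\end{equation}
Consequently
\begin{equation}\label{1.4}
\int|v|^2\{Q_e(f,g)+Q_e(g,f)\}\,dv=-\frac{1-e^2}{4}\iint f(v_*)g(v)|V|^3\,dv_*dv .
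\end{equation}
We fix $\lambda>0$ and $a\in(0,1]$, and set
\begin{equation}\label{1.5}
1-e^2=\lambda\epsilon^a,\qquad \eta=\epsilon^a,\qquad \Lambda=\epsilon^{a-1},\qquad \kappa=\frac{2\lambda}{3\sqrt\pi}.
\end{equation}
The gas cools on the time scale $1/\Lambda$. The problem is to find the limit of \eqref{1.1} as $\epsilon\to0$ for flows with variations of order one.

\subsection{Macro-micro decomposition}
The density, velocity and temperature of $F$ are given by
\[
\rho=\int F\,dv,\qquad \rho u=\int vF\,dv,\qquad 3\rho\theta=\int|v-u|^2F\,dv .
\]
Let $\mu(\zeta)=(2\pi)^{-3/2}\exp(-|\zeta|^2/2)$, $b=\sqrt\theta$, and $M_{[\rho,u,\theta]}=\rho b^{-3}\mu((v-u)/b)$. We call a function \emph{microscopic} if its moments against $1,\zeta,|\zeta|^2$ vanish. This property is preserved by translations, dilations and differentiation. Since the temperature will degenerate, we write the decomposition of \cite{LYY} in the form
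\begin{equation}\label{1.6}
F=\frac{\rho}{b^3}\,\Phi(t,x,\zeta),\qquad \zeta=\frac{v-u}{b},\qquad \Phi=\mu+h,\qquad h\text{ microscopic}.
\end{equation}
Put $D_t=\partial_t+u\cdot\nabla_x$ and
\[
\Pi=\int\zeta\otimes\zeta\,h\,d\zeta,\qquad q=\frac12\int|\zeta|^2\zeta\,h\,d\zeta,\qquad
\Gamma=\frac{\sqrt\pi}{32}\iint\Phi\Phi_*|\zeta-\zeta_*|^3\,d\zeta_*d\zeta-1 .
\]
All three vanish when $h=0$. By \eqref{1.4}, the moments of \eqref{1.1} are
\begin{equation}\label{1.7}
\begin{cases}
D_t\rho+\rho\nabla\cdot u=0,\\
\rho D_tu+\nabla\cdot\{\rho b^2(I+\Pi)\}=0,\\
3\rho bD_tb+\rho b^2(I+\Pi):\nabla u+\nabla\cdot(\rho b^3q)=-3\kappa\Lambda\rho^2b^3(1+\Gamma).
\end{cases}
\end{equation}
We write $\mathbf Lh=Q_1(\mu,h)+Q_1(h,\mu)$ for the linearized elastic operator. The Burnett polynomials are $\hat A=\frac12(|\zeta|^2-5)\zeta$ and $\hat B=\zeta\otimes\zeta-\frac13|\zeta|^2I$, and the associated transport coefficients are
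\[
k_1=-\int\hat B_{12}\,\mathbf L^{-1}(\hat B_{12}\mu)\,d\zeta>0,\qquad k_2=-\int\hat A_1\,\mathbf L^{-1}(\hat A_1\mu)\,d\zeta>0 .
\]

\subsection{Cooling flows}
Let $\rho^\ini>0$, $u^\ini$ and $\theta^\ini>0$ be smooth on $\T^3$. We define a reference flow $(\bar\rho,\bar u,\bar\theta)$ with these initial values on an interval $[0,T]$.

If $a=1$, it is a smooth solution with $\bar\rho,\bar\theta>0$ of the \emph{granular Euler system}
\begin{equation}\label{1.8}
D_t\rho+\rho\nabla\cdot u=0,\qquad \rho D_tu+\nabla(\rho\theta)=0,\qquad D_t\theta+\tfrac23\theta\nabla\cdot u=-2\kappa\rho\theta^{3/2}.
\end{equation}
Such a solution exists for small $T$, and we allow any $T$ below its lifespan.

If $0<a<1$, it solves the \emph{pressureless Euler system} together with a cooling law:
\begin{equation}\label{1.9}
D_t\rho+\rho\nabla\cdot u=0,\qquad D_tu=0,\qquad D_t\theta+\tfrac23\theta\nabla\cdot u=-2\kappa\Lambda\rho\theta^{3/2}.
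\end{equation}
We allow any $T$ such that $J=\det(I+t\nabla u^\ini)>0$ on $[0,T]\times\T^3$. At the point $x+tu^\ini(x)$ one has
\begin{equation}\label{1.10}
\bar\rho=\frac{\rho^\ini}{J},\qquad \bar u=u^\ini,\qquad
\bar\theta=\theta^\ini J^{-2/3}\Big(1+\kappa\Lambda\rho^\ini\sqrt{\theta^\ini}\int_0^tJ^{-4/3}dt'\Big)^{-2}.
\end{equation}
Thus only $\bar\theta$ depends on $\epsilon$. For $J\equiv1$ the last formula is Haff's law.

In both cases $\sqrt{\bar\theta}$ is comparable, uniformly in $\epsilon$, to
\[
\sigma(t)=(1+\Lambda t)^{-1}.
\]

\subsection{Main result}
We look for solutions in the class
\begin{equation}\label{1.11}
\exp(|v|/\sigma)F\in C([0,T];H^2_xL^2_v),\qquad \langle v\rangle^{1/2}\exp(|v|/\sigma)F\in L^2(0,T;H^2_xL^2_v).
\end{equation}

\begin{theorem}\label{thm}
Assume \eqref{1.5} with $\lambda>0$ and $0<a\le1$, and let $(\bar\rho,\bar u,\bar\theta)$ and $T$ be as above. There are $\epsilon_0,C,c>0$ such that, for $0<\epsilon<\epsilon_0$, equation \eqref{1.1} with
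\[
F(0)=M_{[\rho^\ini,u^\ini,\theta^\ini]}
\]
has a unique solution $F^\epsilon$ in the class \eqref{1.11}. It is nonnegative. With $(\rho^\epsilon,u^\epsilon,\theta^\epsilon)$ denoting its fluid quantities, the following estimates hold at every point of $[0,T]\times\T^3$.
\begin{itemize}
\item[(a)] The gas is in local equilibrium:
\[
\int\big|F^\epsilon-M_{[\rho^\epsilon,u^\epsilon,\theta^\epsilon]}\big|\exp\Big(\frac{|v-u^\epsilon|}{2\sigma}\Big)dv\le C\epsilon^a .
\]
\item[(b)] If $a=1$, then $|(\rho^\epsilon,u^\epsilon,\theta^\epsilon)-(\bar\rho,\bar u,\bar\theta)|\le C\epsilon$. Moreover, up to errors bounded by $C\epsilon^2+C\epsilon\exp(-ct/\epsilon)$,
\begin{align*}
\int(v-u^\epsilon)\otimes(v-u^\epsilon)F^\epsilon dv&=\rho^\epsilon\theta^\epsilon I-\epsilon k_1\sqrt{\bar\theta}\,\big(\nabla\bar u+\nabla\bar u^{t}-\tfrac23(\nabla\cdot\bar u)I\big),\\
\frac12\int|v-u^\epsilon|^2(v-u^\epsilon)F^\epsilon dv&=-\epsilon k_2\sqrt{\bar\theta}\,\nabla\bar\theta .
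\end{align*}
\item[(c)] If $0<a<1$, then
\[
|\rho^\epsilon-\bar\rho|+|u^\epsilon-\bar u|\le C\epsilon^{1-a},\qquad \big|\theta^\epsilon/\bar\theta-1\big|\le C(\epsilon^a+\epsilon^{1-a}).
\]
\end{itemize}
\end{theorem}

One consequence is that a slight disturbance of a uniform gas produces dense clusters. This phenomenon is known from the simulations of Goldhirsch-Zanetti \cite{GZ}.

\begin{corollary}\label{cor}
Let $0<a<1$, $\delta_0>0$ and $K>1$. Take $\rho^\ini=\theta^\ini=1$ and $u^\ini=(-\delta_0\sin x_1,0,0)$. For all small $\epsilon$, the solution exists up to $T=\delta_0^{-1}(1-\frac1{2K})$ and satisfies $\rho^\epsilon(T,0)\ge K$.
\end{corollary}

\begin{remark}
As far as we know, Theorem \ref{thm} is the first rigorous derivation of \eqref{1.8} from \eqref{1.1}, and the first derivation of \eqref{1.9} with its temperature law in more than one dimension. For $a=1$, the formula for the heat flux shows that the rate in \textup{(a)} is optimal whenever $\bar\theta$ is not constant in $x$.
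\end{remark}

\begin{remark}
For $a<1$ and $t>0$ the thermal speed is of order $\epsilon^{1-a}$, so $F^\epsilon$ tends to $\bar\rho\,\delta_{v=\bar u}$. Parts \textup{(a)} and \textup{(c)} resolve this Dirac mass: they identify both its width and its Gaussian shape.
\end{remark}

\begin{remark}
We do not treat a fixed $e<1$, nor times after the formation of shocks or caustics. In Corollary \ref{cor} the threshold for $\epsilon$ depends on $\delta_0$ and $K$. It is therefore not a statement of Lyapunov instability at fixed parameters.
\end{remark}

\subsection{Relevant literature}
For elastic collisions, the limit to smooth compressible Euler flows goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}. We refer to Guo-Jang-Jiang \cite{GJJ} for the $L^2$--$L^\infty$ method, Duan-Li \cite{DL} for non-cutoff kernels with polynomial tails, Duan-Yang-Yu \cite{DYY,DYY2} for the Landau equation, and Choe-Kang-Kim \cite{CKK} for recent progress on Riemann solutions. In these works the collision operator has exact Maxwellian equilibria, and the temperature stays away from zero.

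For inelastic collisions, compressible fluid equations have been derived formally; see Brey-Dufty-Kim-Santos \cite{BDKS} and Carlen-Chow-Grigo \cite{CCG}. Part (b) justifies the stress tensor and the heat flux at the first order of the expansion of Sela-Goldhirsch \cite{SG}, in which the Knudsen number and the inelasticity are both small.

Two rigorous results are closest to ours. Alonso-Lods-Tristani \cite{ALT1,ALT2} considered $1-e=O(\epsilon^2)$ and fluctuations of size $\epsilon$ around the homogeneous cooling state. They obtained a forced incompressible Navier-Stokes-Fourier system in self-similar variables. Jabin-Rey \cite{JR} derived the pressureless Euler system from a one-dimensional granular model. Their result is not restricted to smooth flows, but it relies on the one-dimensional structure. Theorem \ref{thm} concerns large three-dimensional flows, with an inelasticity much stronger than in \cite{ALT1,ALT2}.

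\subsection{Main strategy of the proof}
We take from \cite{DYY} the following plan. One rescales the equation with a free power of $\epsilon$, subtracts the slowly varying microscopic correction, and estimates the perturbation in an energy whose derivatives carry powers of $\epsilon$. The fluid and non-fluid parts are treated separately at the lowest order, and together at the top order. Here the free exponent is fixed by the cooling. On the length scale $1/\Lambda$, the effective Knudsen number and the inelasticity are both of size $\eta$.

Three further points are needed.

First, the gas cools by an unbounded factor, and the tails of a cooling gas are not Gaussian. We measure velocities in units of $\sigma(t)$ and use the weight
\[
w=\big(M+\delta\exp(-2|\xi|)\big)^{-1},\qquad \xi=(v-u)/\sigma .
\]
The elastic operator is coercive in this weight uniformly in $\delta$, and its lack of symmetry on the collision invariants tends to zero with $\delta$. This norm is an optimized form of Caflisch's splitting \cite{Ca}, in the spirit of Gualdani-Mischler-Mouhot \cite{GMM}.

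Second, $Q_e-Q_1$ is of size $\eta$ only at the cost of regularity or decay in velocity. We use that bound only on smooth, rapidly decaying functions. On the rest of the perturbation it is enough that the linearized operators converge in norm, with no rate.

Third, the energy inequality allows a growth by a power of $\Lambda$. We compensate with an approximate solution of arbitrarily high accuracy, whose relevant bounds do not depend on the order of approximation. It is built by an iteration that also contains the initial layer.

Rescaling the velocity by the thermal speed is a standard device for granular gases \cite{MM1,FR}. The angular estimate in Lemma \ref{lem.Q} follows the idea of Alonso-Carneiro-Gamba \cite{ACG}, and the kernel used there is of Carleman type, cf.~\cite{AL}. The moment argument of Subsection \ref{sec3.3} is due to Kawashima \cite{Ka} and Guo \cite{Guo}.

\subsection{Organization of the paper}
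Section \ref{sec2} introduces the approximate solution and the equation for the perturbation. Section \ref{sec3} contains the energy estimates. Theorem \ref{thm} and Corollary \ref{cor} are proved in Section \ref{sec4}. The appendix, Section \ref{sec5}, proves the estimates on the collision operator and constructs the approximate solution. It does not use Sections \ref{sec3} and \ref{sec4}.

\section{Reformulation of the problem}\label{sec2}

\subsection{Scaling and the approximate solution}
Set
\begin{equation}\label{2.1}
\tau=t+\Lambda^{-1},\qquad z=\frac\sigma b,\qquad Y=(\rho,u,z),\qquad s=\frac1\eta\ln(1+\Lambda t).
\end{equation}
Then $\tau\le T+1$, $\sigma\tau=1/\Lambda$, $\epsilon/\sigma=\eta\tau$ and $\partial_s=\eta\tau\partial_t$. System \eqref{1.7} becomes
\begin{equation}\label{2.2}
D_t\rho+\rho\nabla\cdot u=0,\qquad D_tu=\sigma^2\mathcal A,\qquad D_t(\tau z)-\tfrac13\tau z\,\nabla\cdot u=\kappa\rho+\mathcal B,
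\end{equation}
where $\mathcal A=\mathcal A^0(Y)+\mathcal A^1(Y,h)$ and
\begin{gather*}
\mathcal A^0=-\rho^{-1}\nabla(\rho z^{-2}),\qquad \mathcal A^1=-\rho^{-1}\nabla\cdot(\rho z^{-2}\Pi),\\
\mathcal B(Y,h)=\kappa\rho\Gamma+\frac13\tau z\,\Pi:\nabla u+\frac{z^3}{3\Lambda\rho}\nabla\cdot(\rho z^{-3}q).
\end{gather*}
Let $\mathsf X=\tau D_t+(\Lambda z)^{-1}\zeta\cdot\nabla_x$. For any function of the form \eqref{1.6}, the chain rule gives
\begin{equation}\label{2.3}
\epsilon(\partial_t+v\cdot\nabla_x)F-Q_e(F,F)=\frac{\sigma\rho}{b^3}\,\mathcal R,
\end{equation}
where
\[
\mathcal R=\eta\Big\{\mathsf X\Phi+\Phi\,\mathsf X\ln\frac\rho{b^3}-\Big(\frac{\mathsf Xu}{b}+\zeta\,\mathsf X\ln b\Big)\cdot\nabla_\zeta\Phi\Big\}-\frac\rho zQ_e(\Phi,\Phi).
\]
Equations \eqref{2.2} are equivalent to
\begin{equation}\label{2.4}
\begin{gathered}
\mathsf X\ln\rho=-\tau\nabla\cdot u+\frac{\zeta\cdot\nabla\ln\rho}{\Lambda z},\qquad
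\frac{\mathsf Xu}b=\frac z\Lambda\mathcal A+\tau\,\zeta\cdot\nabla u,\\
\mathsf X\ln b=-\frac\tau3\nabla\cdot u-\frac{\kappa\rho+\mathcal B}z-\frac{\zeta\cdot\nabla\ln z}{\Lambda z}.
\end{gathered}
\end{equation}
Substitute \eqref{2.4} into the braces in $\mathcal R$, and call the result $\tau\partial_th+\mathcal C(Y,h)$. The expression $\mathcal C$ contains no time derivative. It depends on $\epsilon$ only through the bounded quantities $\tau$ and $\Lambda^{-1}$. With $\mathcal Q=(Q_e-Q_1)/\eta$, the equation $\mathcal R=0$ reads
\begin{equation}\label{2.5}
\partial_sh=\frac\rho z\,\mathbf Lh+\mathcal N(Y,h),\qquad
\mathcal N=\frac\rho zQ_1(h,h)+\eta\Big\{\frac\rho z\mathcal Q(\Phi,\Phi)-\mathcal C(Y,h)\Big\}.
\end{equation}
The values \eqref{2.4} are exactly those for which the five moments of $\mathcal R$ vanish. Hence $\mathcal N(Y,h)$ is microscopic for every $Y$ and every microscopic $h$.

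Let $\mathcal S$ be the space of smooth functions of $\zeta$ whose derivatives are all $O(\exp(-\ell|\zeta|))$ for every $\ell$. By the Sobolev imbedding, its seminorms may be taken in weighted $L^1$, $L^2$ or $L^\infty$. Let $\fC$ be the set of families, indexed by small $\epsilon$, of functions on $[0,T]\times\T^3$ whose $x$-derivatives of every order are continuous and bounded uniformly in $\epsilon$. Let $\fS$ be the analogous set of $\mathcal S$-valued functions. Thus $h\in\eta\fS$ means $h/\eta\in\fS$. Finally, put
\[
Y_0=(\bar\rho,\bar u,\sigma/\sqrt{\bar\theta}),\qquad
\iota=\begin{cases}\epsilon,&a=1,\\ \epsilon^{\min(a,1-a)},&a<1.\end{cases}
\]
Note that $Y_0\in\fC$, that its first and last components are bounded below, and that $\eta\le\iota$.

\begin{proposition}\label{prop.app}
For each $n\ge1$ there are $Y_n=(\rho_n,u_n,z_n)\in\fC$ and a microscopic $h_n\in\eta\fS$, of class $C^1$ in time, with $Y_n(0)=Y_0(0)$ and $h_n(0)=0$, such that:
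\begin{itemize}
\item[(i)] $Y_n-Y_0\in\iota\fC$ and $h_n-h_1\in\eta\iota\fS$. If $a<1$, then $(\rho_n-\bar\rho,u_n-\bar u)\in\Lambda^{-1}\fC$.
\item[(ii)] $Y_n$ solves \eqref{2.2} with right-hand sides $\mathcal A_n\in\mathcal A^0(Y_0)+\iota\fC$ and $\mathcal B_n\in\iota\fC$.
\item[(iii)] The residual $\mathcal R_n$ of $(Y_n,h_n)$ belongs to $\iota^n\fS$.
\end{itemize}
Moreover, $h_1$ solves $\partial_sh_1=(\rho_0/z_0)\mathbf Lh_1+\mathcal N(Y_0,0)$, where $Y_0=(\rho_0,u_0,z_0)$.
\end{proposition}

The proof is in Subsection \ref{sec5.3}. We will use the following consequence of (i) and (ii). Any fixed seminorm of $Y_n$, $1/\rho_n$, $1/z_n$, $h_n/\eta$, $\mathcal A_n$ or $\mathcal B_n$ is bounded by a constant \emph{independent of $n$}, provided $\epsilon$ is small enough depending on $n$. In Sections \ref{sec2}--\ref{sec4}, the constants $C$, $c$ and those in $O(\cdot)$ are independent of $n$ in this sense.

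\subsection{Equation for the perturbation}
Fix $n$, and write $(\rho,u,z,h)$ for $(\rho_n,u_n,z_n,h_n)$. We use the variables
\[
s,\qquad y=\frac x\epsilon\in\epsilon^{-1}\T^3,\qquad \xi=\frac{v-u}\sigma,
\]
and continue to write $F$ for $\sigma^3F$. With $\mathsf u=u/\sigma$ and $\sD=\partial_s+\mathsf u\cdot\nabla_y$, equation \eqref{1.1} becomes $\sT F=Q_e(F,F)$, where
\begin{equation}\label{2.6}
\sT=\sD+\xi\cdot\nabla_y+\eta\,\mathsf b\cdot\nabla_\xi+3\eta,\qquad \mathsf b=\xi-\tau\,\xi\cdot\nabla_xu-\Lambda^{-1}\mathcal A_n .
\end{equation}
The field $\mathsf b$ is affine in $\xi$ with bounded coefficients. The drift $\mathsf u$ is large when $a<1$, but only its derivatives will enter. Since $\nabla_y\mathsf u=\eta\tau\nabla_xu$, \eqref{2.2} gives
\begin{equation}\label{2.7}
|\nabla_y\mathsf u|+|\nabla^2_y\mathsf u|+|\nabla_y(\rho,z)|+|\sD(\rho,z)|\le C\eta .
\end{equation}
In these variables the approximate solution and its Maxwellian are
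\[
\bar F=\rho z^3(\mu+h)(z\xi),\qquad M=\rho z^3\mu(z\xi).
\]
The function $M$ ranges over a fixed compact family $\mathcal M$ of centered Maxwellians. By \eqref{2.3},
\[
\bar R:=\sT\bar F-Q_e(\bar F,\bar F)=\rho z^3\mathcal R_n(z\xi).
\]
The derivative $\partial_{y_j}$ at fixed $v$ is
\[
\nabla_j=\partial_{y_j}-\partial_{y_j}\mathsf u\cdot\nabla_\xi .
\]
These operators commute with each other and with $\sT$, and they obey Leibniz's rule on $Q_e$. Put
\[
f=F-\bar F,\qquad f_\alpha=\nabla^\alpha f,\qquad L_e=Q_e(M,\cdot)+Q_e(\cdot,M).
\]
Then $f|_{s=0}=0$, and for $|\alpha|\le2$,
\begin{equation}\label{2.8}
\sT f_\alpha=L_ef_\alpha+S_\alpha,\qquad
S_\alpha=\nabla^\alpha\{Q_e(\bar F,f)+Q_e(f,\bar F)+Q_e(f,f)-\bar R\}-L_ef_\alpha .
\end{equation}

\subsection{Notations and norms}
Let $E(\xi)=\exp(-2|\xi|)$ and, for $0<\delta\le1$, $w=(M+\delta E)^{-1}$. Define
\[
|f|^2=\int f^2E^{-1}d\xi,\qquad |f|_\pm=|\langle\xi\rangle^{\pm1/2}f|,\qquad |f|_w^2=\int f^2w\,d\xi .
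\]
Double bars denote the $L^2_y$ norms of these quantities, or of functions of $y$. Since $M\le CE$,
\begin{equation}\label{2.9}
cE^{-1}\le w\le\delta^{-1}E^{-1}.
\end{equation}
Constants may depend on $\delta$ only when they are written $C_\delta$.

Let $\psi=(\psi_0,\dots,\psi_4)$ be an orthonormal basis of $\mathrm{span}\{1,\xi,|\xi|^2\}$ in $L^2(Md\xi)$, depending smoothly on $(\rho,z)$. Set
\[
\phi_\alpha=\int\psi f_\alpha\,d\xi,\qquad g_\alpha=f_\alpha-M\psi\cdot\phi_\alpha,\qquad \phi=\phi_0,\quad g=g_0 .
\]
Each $g_\alpha$ is microscopic. The energy functionals are
\[
\mathcal E=\sum_{|\alpha|\le2}\|f_\alpha\|^2,\qquad \mathcal E_+=\sum_{|\alpha|\le2}\|f_\alpha\|_+^2,
\]
and the dissipation is $\mathcal D=\mathcal D_1+\mathcal D_2$, where
\[
\mathcal D_1=\sum_{|\alpha|\le2}\|g_\alpha\|_+^2,\qquad \mathcal D_2=\sum_{1\le|\alpha|\le2}\|\phi_\alpha\|^2 .
\]
Clearly $\mathcal E_+\le C(\mathcal E+\mathcal D)$. By Proposition \ref{prop.app}(iii),
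\begin{equation}\label{2.10}
\mathsf r:=\sup_s\sum_{|\alpha|\le2}\|\nabla^\alpha\bar R\|\le C_n\epsilon^{-3/2}\iota^n .
\end{equation}

\section{A priori estimates}\label{sec3}

Consider a solution in the class \eqref{1.11} on a time interval on which
\begin{equation}\label{3.1}
\mathcal E(s)\le\eta^2 .
\end{equation}
We write $\Err$ for any quantity bounded by $C_\delta(\eta\mathcal E_++\eta^{-1}\mathsf r^2)$. We begin with four facts that will be used throughout.

\smallskip
\emph{The source terms.} By \eqref{2.7}, $|\partial_{y_j}|f||\le|\nabla_jf|+C\eta|f|$, and the same holds for $|\cdot|_+$. The imbeddings $H^1\subset L^4\cap L^6$ and $W^{1,6}\subset L^\infty$ are uniform on the tori $\epsilon^{-1}\T^3$. Therefore
\begin{equation}\label{3.2}
\big\||f|\big\|_{L^\infty_y}+\sum_j\big\||\nabla_jf|\big\|_{L^4_y}\le C\mathcal E^{1/2},
\end{equation}
and likewise with $|\cdot|_+$ and $\mathcal E_+$. Also $|\bar F-M|_++|\nabla^\alpha\bar F|_+\le C\eta$ for $1\le|\alpha|\le2$. Leibniz's rule and \eqref{5.1} give
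\begin{equation}\label{3.3}
\|S_\alpha\|_-\le C(\eta+\mathcal E^{1/2})\mathcal E_+^{1/2}+\mathsf r .
\end{equation}
Under \eqref{3.1}, both $\|S_\alpha\|_-\mathcal E_+^{1/2}$ and $\|S_\alpha\|_-^2$ are therefore of the form $\Err$.

\smallskip
\emph{Moments.} Let $p(\xi)$ be a polynomial whose coefficients are smooth functions of $(\rho,z)$, and let $\mathbf 1_j$ be the $j$-th unit multi-index. Integration by parts in $\xi$ and \eqref{2.7} give, for $|\alpha|\le1$,
\begin{align}
\partial_{y_j}\int pf_\alpha\,d\xi&=\int pf_{\alpha+\mathbf 1_j}\,d\xi+O(\eta|f_\alpha|),\label{3.4}\\
\sD\int pf_\alpha\,d\xi+\nabla_y\cdot\int\xi pf_\alpha\,d\xi&=\int pL_ef_\alpha\,d\xi+O(\eta|f_\alpha|+|S_\alpha|_-).\label{3.5}
\end{align}
Since $L_1(M\psi)=0$, Lemma \ref{lem.S} and \eqref{1.4} give
\begin{equation}\label{3.6}
|L_e(M\psi)|\le C\eta,\qquad \Big|\int\psi L_ef_\alpha\,d\xi\Big|\le C\eta|f_\alpha| .
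\end{equation}

\smallskip
\emph{Transport.} The vector field in $\sT$ has divergence $O(\eta)$ in $(y,\xi)$. Since $Mw\le\delta^{-1}M/E$ has Gaussian decay, we have
\[
|(\sD+\xi\cdot\nabla_y)w|\le C\eta\langle\xi\rangle^3Mw^2\le C_\delta\eta w,\qquad |\nabla_\xi w|\le C_\delta w .
\]
Integrating along the characteristics of $\sT$, we obtain, for $G=g$ or $G=f_\alpha$,
\begin{equation}\label{3.7}
\frac12\frac d{ds}\|G\|_w^2\le\iint(\sT G)\,G\,w\,d\xi dy+C_\delta\eta\|G\|_+^2 .
\end{equation}
The same inequality holds with $w$ replaced by $E^{-1}$.

\smallskip
\emph{Defect of symmetry.} The function $1-Mw$ lies in $(0,1)$ and tends to zero locally uniformly as $\delta\to0$. Hence
\[
\gamma_\delta:=\sup_{M\in\mathcal M}\Big(\int\langle\xi\rangle^7(1-Mw)^2E\,d\xi\Big)^{1/2}\to0\qquad(\delta\to0).
\]
For a polynomial $p$ of degree at most three with bounded coefficients, the Cauchy-Schwarz inequality gives
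\begin{equation}\label{3.8}
\Big|\int pM\,G\,w\,d\xi-\int pG\,d\xi\Big|\le C\gamma_\delta|G|_- .
\end{equation}
With $\gamma(e)$ from \eqref{5.3}, we set $\gamma=\gamma_\delta+\delta^{-1}\gamma(e)$. We take $\delta$ small enough for Lemma \ref{lem.coer} to apply.

\subsection{Lower order energy estimates}\label{sec3.1}
Let $A_k=\int\xi_k\psi\otimes\psi M\,d\xi$ and $\mathsf j_k=\int\xi_k\psi g\,d\xi$. Taking $p=\psi$ in \eqref{3.5} and using \eqref{3.6}, we find
\begin{equation}\label{3.9}
\sD\phi+\sum_k\partial_{y_k}(A_k\phi+\mathsf j_k)=O(\eta|f|+|S_0|_-).
\end{equation}
The matrices $A_k$ are symmetric, and $\nabla_yA_k$ and $\nabla_y\cdot\mathsf u$ are $O(\eta)$. Multiplying by $\phi$ therefore gives
\begin{equation}\label{3.10}
\frac12\frac d{ds}\|\phi\|^2\le\sum_k\int\partial_{y_k}\phi\cdot\mathsf j_k\,dy+\Err .
\end{equation}
Moreover, by \eqref{3.4} and \eqref{3.9},
\begin{equation}\label{3.11}
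\|\sD\phi\|+\|\nabla_y\phi\|\le C(\mathcal D^{1/2}+\eta\|f\|+\|S_0\|_-).
\end{equation}

The microscopic part solves
\[
\sT g=L_1g+(L_e-L_1)g-M\psi\cdot(\sD\phi+\xi\cdot\nabla_y\phi)+\big\{S_0+\phi\cdot L_e(M\psi)-\phi\cdot\sT(M\psi)\big\}.
\]
We multiply by $gw$ and treat the four terms in turn.
\begin{itemize}
\item By Lemma \ref{lem.coer} and \eqref{2.9}, the first contributes at most $-c\|g\|_+^2$.
\item By \eqref{5.3}, the second contributes at most $\delta^{-1}\gamma(e)\|g\|_+^2$.
\item For the third we use \eqref{3.8}, \eqref{3.11} and $\int\psi g\,d\xi=0$. It contributes at most
\[
-\sum_k\int\partial_{y_k}\phi\cdot\mathsf j_k\,dy+C\gamma_\delta\mathcal D+\Err .
\]
\item The last contributes $\Err$, by \eqref{3.3}, \eqref{3.6} and the bound $|\sT(M\psi)|\le C\eta$.
\end{itemize}
We insert these bounds into \eqref{3.7} and add \eqref{3.10}. The terms with $\mathsf j_k$ cancel, and we obtain
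\begin{equation}\label{3.12}
\frac12\frac d{ds}\big(\|\phi\|^2+\|g\|_w^2\big)+c\|g\|_+^2\le C\gamma\mathcal D+\Err .
\end{equation}

\subsection{High order energy estimates}\label{sec3.2}
For $1\le|\alpha|\le2$ we apply \eqref{3.7} to $f_\alpha$ as a whole, so that no derivative is lost in the transport term. Write
\[
\int L_ef_\alpha\,f_\alpha w\,d\xi=\int L_1g_\alpha\,g_\alpha w\,d\xi+\phi_\alpha\cdot\int\psi M\,L_1g_\alpha\,w\,d\xi+\int(L_e-L_1)f_\alpha\,f_\alpha w\,d\xi .
\]
The first term is at most $-c|g_\alpha|_+^2$. The function $L_1g_\alpha$ is microscopic and $|L_1g_\alpha|_-\le C|g_\alpha|_+$. Hence \eqref{3.8} bounds the second term by $C\gamma_\delta|\phi_\alpha||g_\alpha|_+$. The third is at most $\delta^{-1}\gamma(e)|f_\alpha|_+^2$. Since $|\alpha|\ge1$, the integrals in $y$ of the last two bounds are at most $C\gamma\mathcal D$.

Define
\[
\mathcal H_0=\|\phi\|^2+\|g\|_w^2+\sum_{1\le|\alpha|\le2}\|f_\alpha\|_w^2,\qquad\text{so that}\qquad c\,\mathcal E\le\mathcal H_0\le C_\delta\mathcal E .
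\]Together with \eqref{3.3} and \eqref{3.12}, the above gives
\begin{equation}\label{3.13}
\frac{d}{ds}\mathcal H_0+c\mathcal D_1\le C\gamma\mathcal D+\Err .
\end{equation}

\subsection{Dissipation of the fluid part}\label{sec3.3}
Fix $|\alpha|\le1$. With $\zeta=z\xi$, define
\[
(\mathsf n,\mathsf v,\vartheta,\Theta,\Xi)=\frac1\rho\int\Big(1,\zeta,\frac{|\zeta|^2-3}3,\hat B(\zeta),\hat A(\zeta)\Big)f_\alpha\,d\xi .
\]
Then $f_\alpha-g_\alpha=M(\mathsf n+\mathsf v\cdot\zeta+\frac12\vartheta(|\zeta|^2-3))$, while $\Theta$ and $\Xi$ are moments of $g_\alpha$ alone. Put
\[
\mathsf m=|g_\alpha|_++\sum_j|g_{\alpha+\mathbf 1_j}|+\eta|f_\alpha|+|S_\alpha|_-,\qquad\text{so that}\qquad\|\mathsf m\|^2\le C\mathcal D_1+\Err .
\]
Every polynomial moment of $g_\alpha$ is a moment of $f_\alpha$ against a polynomial orthogonal to $\psi$ in $L^2(Md\xi)$. By \eqref{3.4}, its $y$-gradient is $O(\mathsf m)$. Also $|L_ef_\alpha|_-\le C\mathsf m$ by \eqref{3.6}. Computing the Gaussian integrals in \eqref{3.5}, we get, modulo $O(\mathsf m)$,
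\begin{gather*}
z\,\sD\mathsf n=-\nabla_y\cdot\mathsf v,\qquad z\,\sD\mathsf v=-\nabla_y(\mathsf n+\vartheta),\qquad z\,\sD\vartheta=-\tfrac23\nabla_y\cdot\mathsf v,\\
z\,\sD\Theta=-2\mathring{\mathsf v},\qquad z\,\sD\Xi=-\tfrac52\nabla_y\vartheta .
\end{gather*}
Here $\mathring{\mathsf v}$ is the symmetric traceless part of $\nabla_y\mathsf v$. On the torus, $\|\mathring{\mathsf v}\|^2\ge\frac12\|\nabla_y\mathsf v\|^2$.

For functions $P_1,P_2$ of $(s,y)$, integration by parts and \eqref{2.7} give
\[
\frac d{ds}\int P_1\partial_{y_j}P_2\,dy=\int\big(\sD P_1\,\partial_{y_j}P_2-\partial_{y_j}P_1\,\sD P_2\big)dy+O(\eta\|P_1\|\|\nabla_yP_2\|).
\]
Writing $N=\|\nabla_y(\mathsf n,\mathsf v,\vartheta)\|$, we deduce
\begin{align*}
\frac d{ds}\int(\Theta:\nabla_y\mathsf v+\Xi\cdot\nabla_y\vartheta)\,dy+c\|\nabla_y(\mathsf v,\vartheta)\|^2&\le C\|\mathsf m\|(N+\|\mathsf m\|)+\Err,\\
\frac d{ds}\int\mathsf v\cdot\nabla_y\mathsf n\,dy+c\|\nabla_y\mathsf n\|^2&\le C\|\nabla_y(\mathsf v,\vartheta)\|^2+C\|\mathsf m\|^2+\Err .
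\end{align*}
Add a small multiple of the second inequality to the first, and absorb $C\|\mathsf m\|N$ by Young's inequality. By \eqref{3.4}, $\sum_j\|\phi_{\alpha+\mathbf 1_j}\|^2\le CN^2+\Err$. Summing over $|\alpha|\le1$, we obtain a functional $\mathcal I$ with
\begin{equation}\label{3.14}
|\mathcal I|\le C\mathcal E,\qquad \frac d{ds}\mathcal I+c\mathcal D_2\le C\mathcal D_1+\Err .
\end{equation}

\section{Stability and convergence rate}\label{sec4}

\noindent{\it Proof of Theorem \ref{thm}.} We divide the proof into four steps.

\smallskip
\emph{Step 1. Local existence, positivity and uniqueness.} For fixed $\epsilon$, the class \eqref{1.11} consists of those $F=\bar F+f$ for which each $f_\alpha$, $|\alpha|\le 2$, is continuous in $\|\cdot\|$ and square integrable in $\|\cdot\|_+$.

Suppose that $\mathcal E(s_1)\le\eta^2$ and $\mathsf r\le\eta$. Write $L_e=-\nu_M+K_e$, where $\nu_M\ge c\langle\xi\rangle$. Given $\hat f$, solve
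\[
\sT f+\nu_Mf=K_e\hat f+Q_e(\bar F-M,\hat f)+Q_e(\hat f,\bar F-M)+Q_e(\hat f,\hat f)-\bar R
\]
along characteristics, with the prescribed value at $s_1$. Let $[f]^2=\sup\mathcal E+\int\mathcal E_+\,ds$ on $[s_1,s_1+s_0]$. By \eqref{5.2}, $\|K_e\hat f_\alpha\|^2\le C\|\hat f_\alpha\|\|\hat f_\alpha\|_+$. Derivatives falling on $M$ give terms of size $\eta$, as in \eqref{3.3}. Hence \eqref{3.7} with the weight $E^{-1}$ yields
\[
[f]\le C\eta+C\big(s_0^{1/4}+\eta+[\hat f]\big)[\hat f],
\]
and the corresponding bound holds for differences. For a small $s_0$ independent of $s_1$, the map $\hat f\mapsto f$ is a contraction on a ball of radius $C\eta$. This gives a local solution, with $\sup_y|F-M|\le C\eta$ by \eqref{3.2}.

For this solution, $\nu_F\ge c\langle\xi\rangle$. The negative part $F_-$ satisfies
\[
\sT F_-+\nu_FF_-\le Q_e^+(F_-,F^\sharp)+Q_e^+(F^\sharp,F_-),\qquad F^\sharp(\xi)=M(\xi)+\mathrm{abs}\big(F(\xi)-M(\xi)\big).
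\]
Multiplying by $F_-E^{-1}$ and using \eqref{5.1} and \eqref{5.2}, we obtain
\[
\frac d{ds}\|F_-\|^2\le C\big(1+\sup_y|F-M|_+^2\big)\|F_-\|^2 .
\]
The coefficient is integrable in $s$, so nonnegativity is propagated.

The difference $d$ between $F$ and another solution in the class \eqref{1.11} solves
\[
\sT d=L_ed+Q_e(F-M,d)+Q_e(d,F-M)-Q_e(d,d).
\]
It satisfies the same differential inequality as $F_-$, as long as $\sup_y|d|$ is small. By continuity in time, this proves uniqueness.

\smallskip
\emph{Step 2. Existence on $[0,T]$.} Let $\mathcal H=\mathcal H_0+c_1\mathcal I$. We choose $c_1>0$ small and independent of $\delta$, so that \eqref{3.13} and \eqref{3.14} give $c\,\mathcal E\le\mathcal H\le C_\delta\mathcal E$ and
\[
\frac d{ds}\mathcal H+c\mathcal D\le C\big(\gamma_\delta+\delta^{-1}\gamma(e)\big)\mathcal D+C_\delta\eta(\mathcal E+\mathcal D)+C_\delta\eta^{-1}\mathsf r^2 .
\]
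Now fix $\delta$ with $C\gamma_\delta\le c/4$. For small $\epsilon$, the remaining multiples of $\mathcal D$ on the right are absorbed as well, because $\gamma(e)\to0$ and $\eta\to0$. Therefore
\[
\frac d{ds}\mathcal H\le C_*\eta\mathcal H+C_*\eta^{-1}\mathsf r^2,\qquad\mathcal H(0)=0,
\]
where $C_*$ does not depend on $n$. Since $\exp(\eta s)=1+\Lambda t$, Gronwall's inequality and \eqref{2.10} give
\[
\mathcal E\le C_n(1+\Lambda T)^{C_*}\eta^{-2}\epsilon^{-3}\iota^{2n}.
\]
Here $\Lambda\le1/\epsilon$, and $\iota$ is a fixed positive power of $\epsilon$. We fix $n$ so large that, for all small $\epsilon$, the right side is at most $\epsilon^4$ and $\mathsf r\le\eta$. As $\epsilon^4<\eta^2/2$, this improves \eqref{3.1}. By Step 1 the solution extends to $t=T$, and \eqref{3.2} gives
\begin{equation}\label{4.1}
\sup_{s,y}|F-\bar F|\le C\epsilon^2 .
\end{equation}

\smallskip
\emph{Step 3. The rates.} In the variable $\xi$, the function $\bar F$ has density $\rho_n$, mean zero and temperature $z_n^{-2}$. Hence \eqref{4.1} implies
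\begin{equation}\label{4.2}
|\rho^\epsilon-\rho_n|+\sigma^{-1}|u^\epsilon-u_n|+|\sigma^{-2}\theta^\epsilon-z_n^{-2}|\le C\epsilon^2 .
\end{equation}
Combined with Proposition \ref{prop.app}(i), this proves (c) and the first claim of (b).

By \eqref{4.2}, the Maxwellian of $F$ differs from $M$ by $O(\epsilon^2)$ in the norm $|\cdot|$. Also $|F-M|\le C\eta$. Since $|\cdot|$ controls the $L^1$ norm with weight $\exp(|\xi|/2)$, part (a) follows.

\smallskip
\emph{Step 4. The laws of Newton and Fourier.} Let $a=1$ and $\bar b=\sqrt{\bar\theta}$. Then $\tau z_0=1/\bar b$. Since $\nabla_\zeta\mu=-\zeta\mu$ and $\mathcal N$ is microscopic, \eqref{2.4} and \eqref{2.5} give
\[
\mathcal N(Y_0,0)=-\epsilon\tau\,\mu\,(\hat B:\nabla\bar u+2\hat A\cdot\nabla\bar b)+\epsilon\frac{\bar\rho}{z_0}\,G_\epsilon .
\]
Here $G_\epsilon(\zeta)$ is the microscopic part of $\mathcal Q(\mu,\mu)$. It is radial, and it is bounded in $\mathcal S$. Put
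\[
h^*=-\frac{z_0}{\bar\rho}\mathbf L^{-1}\mathcal N(Y_0,0)=\frac{\epsilon}{\bar\rho\bar b}\,\mathbf L^{-1}\big[\mu(\hat B:\nabla\bar u+2\hat A\cdot\nabla\bar b)\big]-\epsilon\,\mathbf L^{-1}G_\epsilon .
\]
The reference flow is smooth in time, so $|h^*|\le C\epsilon$ and $|\partial_sh^*|\le C\epsilon^2$. The difference $h_1-h^*$ solves \eqref{5.7} with source $-\partial_sh^*$. Using \eqref{5.8} and $h_n-h_1\in\epsilon^2\fS$, we obtain
\[
|h_n-h^*|\le C\epsilon^2+C\epsilon\exp(-ct/\epsilon).
\]
By \eqref{4.1} and \eqref{4.2}, the traceless stress and the heat flux of $F^\epsilon$ are, up to errors of this size,
\[
\bar\rho\bar b^2\int\hat Bh^*d\zeta\qquad\text{and}\qquad\bar\rho\bar b^3\int\hat Ah^*d\zeta .
\]
The operator $\mathbf L$ commutes with orthogonal transformations. Hence the radial term contributes nothing, and the remaining integrals reduce to $k_1$ and $k_2$. This gives the two formulas in (b). \qed

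\medskip
\noindent{\it Proof of Corollary \ref{cor}.} Here $J=1-\delta_0t\cos x_1\ge1/(2K)$ on $[0,T]$. The point $x=0$ does not move, so \eqref{1.10} gives $\bar\rho(T,0)=2K$. The claim follows from Theorem \ref{thm}(c). \qed

\section{Appendix}\label{sec5}

In this section the velocity is called $v$. We fix any $\ell\ge1$, take $E=\exp(-2\ell|v|)$, and define $w$, $|\cdot|$, $|\cdot|_\pm$ and $|\cdot|_w$ as before. Constants may depend on $\ell$ and on the compact family $\mathcal M$, which we assume contains $\mu$. They do not depend on $e\in[0,1]$.

\subsection{Estimates on the collision operator}

\begin{lemma}\label{lem.Q}
For $M\in\mathcal M$,
\begin{gather}
|Q_e^+(f,g)|_-+|Q^-(f,g)|_-\le C(|f||g|_++|f|_+|g|),\label{5.1}\\
|Q_e^+(M,f)|+|Q_e^+(f,M)|+|Q^-(f,M)|\le C|\langle v\rangle^{1/4}f|,\label{5.2}\\
|(L_e-L_1)f|_-\le\gamma(e)|f|_+,\qquad\text{where }\gamma(e)\to0\text{ as }e\to1 .\label{5.3}
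\end{gather}
\end{lemma}

\begin{proof}
The bounds for $Q^-$ follow from $|\nu_f(v)|\le C\langle v\rangle|f|$.

For the gain term, fix the velocity $p$ of one incoming particle, and write that of the other as $p+W$. After replacing $\omega$ by $-\omega$ if necessary, \eqref{1.2} involves
\[
v'=p+a_1W+a_2|W|\omega,\qquad a_2=\frac{1+e}4,\qquad a_1=\begin{cases}1-a_2,&p=v_*,\\ a_2,&p=v.\end{cases}
\]
The ratio $r=|v'-p|/|W|$ satisfies $r^2=a_1^2+a_2^2+2a_1a_2\,\omega\cdot W/|W|$. Under $d\omega$ it therefore has the law $r\,dr/(2a_1a_2)$ on a subinterval of $[0,1]$. For fixed $r$, the direction of $v'-p$ is uniform on a circle around $W/|W|$, whose angular radius depends only on $r$.

Averaging over such circles is a contraction on $L^2(\mathbb S^2)$, and the dilation $W\mapsto rW$ has norm $r^{-3/2}$ on $L^2(\R^3)$. Minkowski's inequality then gives, for $m\ge0$,
\begin{equation}\label{5.4}
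\Big\|\int m(r)H(v')\,d\omega\Big\|_{L^2(dW)}\le8\int_0^1m(r)r^{-1/2}dr\;\|H\|_{L^2}.
\end{equation}
We estimate $Q_e^+$ by duality, testing against $\exp(\ell|v|)H$.

\emph{Proof of \eqref{5.1}.} Split the integral according to which incoming particle is slower, and let $p$ be its velocity. By \eqref{1.3}, $|v'|\le|p+W|+|p|/2$. Also $|W|\le2|p+W|$. Treating the cases $|v'|\ge|p+W|/2$ and $|v'|<|p+W|/2$ separately, we get
\[
|W|\exp\big(\ell(|v'|-|p+W|-|p|)\big)\le C\langle p+W\rangle^{1/2}\langle v'\rangle^{1/2}\exp(-|p|/2).
\]
Apply \eqref{5.4} with $m=1$, and then the Cauchy-Schwarz inequality in $p$.

\emph{Proof of \eqref{5.2}.} Let $p$ be the velocity at which $M$ is evaluated. Since $|v'|\le|p|+r|W|$ and $|p+W|\ge|W|-|p|$,
\[
|W|\exp\big(\ell(|v'|-|p+W|)\big)\le C\exp(2\ell|p|)\,|W|^{1/4}(1-r)^{-3/4}.
\]
Use $|W|^{1/4}\le C\langle p\rangle^{1/4}\langle p+W\rangle^{1/4}$, apply \eqref{5.4} with $m=(1-r)^{-3/4}$, and integrate against $M(p)\,dp$.

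\emph{Proof of \eqref{5.3}.} Only the gain terms depend on $e$. By \eqref{5.2}, their parts with input or output outside the ball $B_R$ have norm at most $CR^{-1/4}$ from $|\cdot|_+$ to $|\cdot|_-$. It remains to prove convergence in norm on $L^2(B_R)$ for fixed $R$.

Let $p$ now be the velocity at which $f$ is evaluated, and let $Z=v'-p\ne0$. For fixed $W$, the law of $Z$ is
\[
\frac{1}{2\pi a_2|W|}\,\delta_0(P)\,dZ,\qquad P=|Z-a_1W|^2-a_2^2|W|^2,
\]
with $\delta_0$ the one-dimensional Dirac mass. On $\{P=0\}$ one computes $|\nabla_WP|=2a_2|Z|$. Hence each gain term has the kernel
\[
k_e(p+Z,p)=\frac1{4\pi a_2^2|Z|}\int_{\{W:\,P=0\}}M(p+W)\,dS(W).
\]
The surface is a plane or a sphere, so its area inside any ball of radius $R'$ is at most $4\pi R'^2$. It follows that $k_e\le C/|Z|$, and that the distant part of the surface contributes uniformly little. As $e\to1$, the surface converges locally smoothly to the plane $\{Z\cdot W=|Z|^2\}$. Thus $k_e-k_1\to0$ pointwise, uniformly for $M\in\mathcal M$. Dominated convergence gives convergence in $L^2(B_R\times B_R)$, that is, in the Hilbert-Schmidt norm.
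\end{proof}

\begin{lemma}\label{lem.S}
The bilinear maps $Q_e$ and $\mathcal Q=(Q_e-Q_1)/\eta$ are bounded from $\mathcal S\times\mathcal S$ to $\mathcal S$, uniformly in $\epsilon$.
\end{lemma}

\begin{proof}
Consider a bilinear map defined weakly by
\[
\varphi\mapsto\iiint f(v_*)g(v)B(V,\omega)\varphi(v')\,d\omega\,dv_*dv,\qquad|B|\le C\langle V\rangle^2 .
\]
Since $|v'|\le|v|+|v_*|$, the total variation of this measure with weight $\exp(\ell|v|)$ is bounded by the product of the $L^1$ norms of $f$ and $g$ with weight $\exp((\ell+1)|v|)$. The map commutes with translations, so Leibniz's rule gives the same bound for all derivatives. Hence it is bounded on $\mathcal S$.

This applies to $Q_e^+$, and also to $Q^-$, with $v$ in place of $v'$. Differentiating \eqref{1.2} in $e$ shows that $\partial_eQ_e$ is the divergence of a map of the above form, with $B=\frac14|V|(V-|V|\omega)$. We conclude by integrating in $e$, since $1-e\le\lambda\eta$.
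\end{proof}

\subsection{Weighted coercivity}
We use the following classical facts on elastic hard spheres; see \cite[Chapter 7]{CIP}. One has $L_1=-\nu_M+K_1$, where $\nu_M$ is comparable to $\langle v\rangle$ and $K_1$ is bounded on $L^2(M^{-1})$. The operator $L_1$ is symmetric on this space, with kernel spanned by $M\psi$. If $P_0$ is the orthogonal projection on the kernel, then
\begin{equation}\label{5.5}
-\int L_1g\,g\,M^{-1}dv\ge c\int\langle v\rangle(g-P_0g)^2M^{-1}dv .
\end{equation}
By scaling, the constants are uniform over $\mathcal M$.

\begin{lemma}\label{lem.coer}
There are $c_0,\delta_1>0$ such that, for all $0<\delta\le\delta_1$, all $M\in\mathcal M$ and all microscopic $g$ with $|g|_+<\infty$,
\[
-\int L_1g\,g\,w\,dv\ge c_0\int\langle v\rangle g^2w\,dv .
\]
\end{lemma}

\begin{proof}
We have the pointwise identity
\[
G^2w=\min\Big\{\frac{G_1^2}{M}+\frac{G_2^2}{\delta E}:\ G_1+G_2=G\Big\}.
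\]
Split $G$ optimally as $G_1+G_2$. Apply the boundedness of $K_1$ on $L^2(M^{-1})$ to $G_1$, and \eqref{5.2} to $G_2$. This gives, uniformly in $\delta$,
\begin{equation}\label{5.6}
|K_1G|_w\le C|\langle v\rangle^{1/4}G|_w .
\end{equation}

Normalize $\int\langle v\rangle g^2w\,dv=1$. Let $g'$ be the restriction of $g$ to $B_R$, and let $g''=g-g'$. By \eqref{5.6},
\[
-\int L_1g\,g\,w\,dv\ge-\int L_1g'\,g'w\,dv+\int\nu_M(g'')^2w\,dv-CR^{-1/4}.
\]
On $B_R$ we have $|Mw-1|\le C_R\delta$. So in the first integral on the right, $w$ can be replaced by $M^{-1}$ with an error at most $C_R\delta$.

The moments of $g'$ are opposite to those of $g''$. They are therefore bounded by
\[
\Big(\int_{|v|>R}|\psi|^2(M+E)\,dv\Big)^{1/2}\le CR^{-1}.
\]
Now \eqref{5.5} for $g'$, together with $M^{-1}\ge w$, yields
\[
-\int L_1g\,g\,w\,dv\ge c-CR^{-1/4}-C_R\delta,
\]
with $c>0$ independent of $R$ and $\delta$. Choose first $R$ and then $\delta_1$.
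\end{proof}

\begin{lemma}\label{lem.relax}
Let $m\in\fC$ with $m\ge c>0$, and let $G\in\fS$ be microscopic. The solution of
\begin{equation}\label{5.7}
\partial_sh=m\,\mathbf Lh+G
\end{equation}
with $h(0)=0$ is microscopic and belongs to $\fS$. For general microscopic data with $|h(0)|<\infty$, and any microscopic source with $\sup_s|G|<\infty$, one has at each $x$
\begin{equation}\label{5.8}
|h(s)|\le C\exp(-cs)|h(0)|+C\sup_s|G| .
\end{equation}
In particular, $\mathbf L^{-1}=-\int_0^\infty\exp(s\mathbf L)\,ds$ is bounded in $|\cdot|$ on microscopic functions.
\end{lemma}

\begin{proof}
By \eqref{5.2}, the form of $-\mathbf L$ on $L^2(E^{-1})$ is closed and sectorial, with domain $\{|h|_+<\infty\}$. So $\mathbf L$ generates a semigroup, which preserves microscopic functions. The scalar factor $m$ is removed by a change of time, and \eqref{5.7} is solvable.

Take $M=\mu$ and $\delta=\delta_1$. Lemma \ref{lem.coer} gives
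\[
\partial_s|h|_w^2\le-c|h|_w^2+C|G|_-^2 .
\]
This proves \eqref{5.8} for each $\ell$, even with $|G|_-$ on the right.

A derivative $\partial_x^\alpha\partial_v^\beta h$ is again microscopic. It solves \eqref{5.7} with the source $\partial_x^\alpha\partial_v^\beta G$, plus terms in which $Q_1$ acts on a derivative of $\mu$ and on a derivative of $h$ of lower total order, multiplied by a derivative of $m$. By \eqref{5.1}, these terms are controlled by lower order derivatives of $h$ with $\ell+1$ in place of $\ell$. Induction on the order, justified by difference quotients, gives $h\in\fS$.
\end{proof}

\subsection{Construction of the approximate solution}\label{sec5.3}
We first solve \eqref{2.2} with given sources and initial value $Y_0(0)$.

\begin{lemma}\label{lem.fluid}
Let $\mathcal B\in\iota\fC$ be given, and let $\epsilon$ be small.
\begin{itemize}
\item[(i)] Let $a=1$ and $\mathcal A'\in\iota\fC$. Then \eqref{2.2} with $\mathcal A=\mathcal A^0(Y)+\mathcal A'$ has a solution $Y\in Y_0+\iota\fC$. If $\mathcal A'$ and $\mathcal B$ change by elements of $\iota^{k+1}\fC$, $k\geq0$, then so does $Y$.
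\item[(ii)] Let $a<1$ and $\mathcal A\in\fC$. Then \eqref{2.2} has a solution $Y\in Y_0+\iota\fC$, with $(\rho-\bar\rho,u-\bar u)\in\Lambda^{-1}\fC$. If $\mathcal A$ changes by an element of $\iota^k\fC$ and $\mathcal B$ by an element of $\iota^{k+1}\fC$, $k\geq0$, then $Y$ changes by an element of $\iota^{k+1}\fC$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the classical theory of symmetrizable hyperbolic systems \cite[Chapter 2]{Ma}. A smooth solution on $[0,T]$ persists under forcing that is small in $L^1_tH^3_x$. Higher Sobolev norms are propagated, and the difference of two smooth solutions is bounded in $L^\infty_tH^j_x$ by the difference of the forces in $L^1_tH^j_x$. In case (i), the system is \eqref{1.8} with a force of size $\epsilon$, so this theory applies directly.

In case (ii), the system is triangular. Since $\int_0^T\sigma^2dt\le\Lambda^{-1}\le\iota$, the same theory applied to $D_tu=\sigma^2\mathcal A$ gives the claims on $u$. The claims on $\rho$ follow from the continuity equation.

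The function $Z=\tau z$ solves a linear transport equation, with initial value $\Lambda^{-1}(\theta^\ini)^{-1/2}$ and source $\kappa\rho+\mathcal B\ge c$. Hence $Z\ge c\tau$ and $\|Z(t)\|_{H^j}\le C_j\tau$. For two solutions, writing $\Delta$ for differences,
\[
\|\Delta Z(t)\|_{H^j}\le C_j\int_0^t\big(\|\Delta u\|_{H^{j+1}}+\|\Delta\rho\|_{H^j}+\|\Delta\mathcal B\|_{H^j}\big)dt' .
\]
Dividing by $\tau\ge t$ gives the claims on $z$, because $Y_0$ is the solution for $\mathcal A=0$ and $\mathcal B=0$.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop.app}.} Start from $Y_0$ and $h_0=0$. Given $(Y_n,h_n)$, let $m_n=\rho_n/z_n$, and define $h_{n+1}$ by Lemma \ref{lem.relax} as the solution of
\begin{equation}\label{5.9}
\partial_sh_{n+1}=m_n\mathbf Lh_{n+1}+\mathcal N(Y_n,h_n),\qquad h_{n+1}(0)=0 .
\end{equation}
Then define $Y_{n+1}$ by Lemma \ref{lem.fluid}, with
\[
\mathcal B_{n+1}=\mathcal B(Y_n,h_{n+1}),\qquad
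\mathcal A_{n+1}=\mathcal A^1(Y_n,h_{n+1})+\begin{cases}\mathcal A^0(Y_{n+1}),&a=1,\\ \mathcal A^0(Y_n),&a<1.\end{cases}
\]

By Lemma \ref{lem.S}, the maps $\mathcal A^0,\mathcal A^1,\mathcal B,\mathcal C$ and $\mathcal N$ are built from uniformly bounded multilinear operations, derivatives in $(x,\zeta)$, and smooth functions of $(\rho,z)$. Moreover, $\mathcal A^1$ and $\mathcal B$ vanish at $h=0$, and each term of $\mathcal N$ is quadratic in $h$ or carries the factor $\eta$. We obtain the following two rules for $Y\in Y_0+\iota\fC$ and $h\in\eta\fS$.
\begin{itemize}
\item One has $\mathcal A^1,\mathcal B\in\eta\fC$ and $\mathcal N\in\eta\fS$.
\item Suppose that $Y$ changes by an element of $\iota^k\fC$, where $k\ge1$. If $h$ changes by an element of $\eta\iota^{k-1}\fS$, then $\mathcal N$ changes by an element of $\eta\iota^k\fS$. If $h$ changes by an element of $\eta\iota^k\fS$, then $\mathcal A^1$ and $\mathcal B$ change by elements of $\eta\iota^k\fC$.
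\end{itemize}
By the first rule, each step of the iteration is defined for small $\epsilon$, with $h_n\in\eta\fS$ and $Y_n\in Y_0+\iota\fC$. We claim that
\begin{equation}\label{5.10}
h_n-h_{n-1}\in\eta\iota^{n-1}\fS,\qquad Y_n-Y_{n-1}\in\iota^n\fC .
\end{equation}
This holds for $n=1$. Assume it for some $n$. Then $h_{n+1}-h_n$ solves \eqref{5.7} with coefficient $m_n$, zero initial value, and source
\begin{equation}\label{5.11}
(m_n-m_{n-1})\mathbf Lh_n+\mathcal N(Y_n,h_n)-\mathcal N(Y_{n-1},h_{n-1})\in\eta\iota^n\fS .
\end{equation}
Hence $h_{n+1}-h_n\in\eta\iota^n\fS$. By the second rule, the terms $\mathcal A^1$ and $\mathcal B$ used at steps $n+1$ and $n$ differ by elements of $\iota^{n+1}\fC$. Also $\mathcal A^0(Y_n)-\mathcal A^0(Y_{n-1})\in\iota^n\fC$. Lemma \ref{lem.fluid} gives $Y_{n+1}-Y_n\in\iota^{n+1}\fC$, which proves \eqref{5.10}. Statements (i) and (ii) follow.

For (iii), \eqref{5.10} shows that $(\mathcal A_n,\mathcal B_n)$ differs from the exact values $(\mathcal A,\mathcal B)(Y_n,h_n)$ by an element of $\iota^n\fC$. By \eqref{2.4}, this difference enters $\mathcal R_n$ with coefficients in $\eta\fS$. The remaining part of $\mathcal R_n$ is
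\[
\partial_sh_n-m_n\mathbf Lh_n-\mathcal N(Y_n,h_n),
\]
which by \eqref{5.9} is the negative of \eqref{5.11}. Thus $\mathcal R_n\in\iota^n\fS$. \qed

\end{document}
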